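\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title{Holomorphic one-forms without zeros are not detected\\ by the diffeomorphism type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kotschick asked whether the compact K\"ahler manifolds which carry a holomorphic one-form without zeros, or which have a smooth morphism onto an abelian variety, can be characterized topologically. The characterizations proposed so far were recently shown to fail. We prove that none exists. In every dimension $n\ge 9$ there are two diffeomorphic smooth projective varieties such that the Albanese map of one is a smooth morphism onto an elliptic curve, while every holomorphic one-form on the other has a zero. The diffeomorphism preserves the Hodge structures. It is obtained from a rational homology cobordism by passing to finite covers.
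\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about two properties of a compact connected K\"ahler manifold $X$.
\begin{enumerate}
\item[(A)] $X$ carries a holomorphic one-form without zeros.
\item[(A$^+$)] $X$ has a smooth morphism onto an abelian variety of positive dimension.
\end{enumerate}
Clearly (A$^+$) implies (A). By Tischler's theorem \cite{T}, applied to the real part of the form, (A) implies that $X$ is a $C^\infty$ fiber bundle over the circle. In 2013 Kotschick asked whether such manifolds can be characterized in purely topological terms, cf.\ the introduction of \cite{CKSW2}. The candidate he proposed for (A) was fibering over the circle \cite{K}.

In dimension at most three this candidate is correct, by work of Kotschick, Schreieder, Hao--Schreieder and Pietig \cite{K,S,HS,P}. It is not correct in general. Starting from a construction of Corr\^ea and Koll\'ar \cite{CK}, counterexamples were found by Schreieder and Wang \cite{SW} and, in dimension five, by Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW1}. The candidates based on Aomoto complexes fail as well \cite{CKSW2}. These results eliminate particular conditions and leave room for a finer one. We show that no condition on the underlying smooth manifold characterizes (A) or (A$^+$).

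We use two devices from \cite{CK,SW,CKSW1}. Twisting by a translation of order six hides cusps from integral homology, and a blow-up makes the fibers simply connected. The differences with these papers are the following.
\begin{itemize}
\item In \cite{CKSW1} a singular morphism is deformed to a $C^\infty$ bundle, which is not required to be holomorphic. Here the total space has to be identified with that of a smooth \emph{projective} family.
\item The cohomology ring of a blow-up records the Chern classes of the normal bundle of the center, and these detect the singular fibers. We choose a center whose Chern character differs from that of a product family only by a class pulled back from the base.
\item We cancel this class by placing the two centers in a projective bundle and in its dual. These are diffeomorphic but have different Chern classes, a phenomenon which goes back to Borel and Hirzebruch \cite{BH}.
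\item The two centers are compared only over $\Q$. The remaining obstructions are torsion, and they disappear in finite covers.
\end{itemize}

To state the results fix an elliptic curve $E$ and identify $\pi_1(E)$ with $\Z^2$. For a space \emph{over $E$}, that is a space $Z$ with a map $f:Z\to E$, denote by:

-- $Z_0$, the fiber $f^{-1}(0)$,

-- $Z(k)$, the pull back of $Z$ by the multiplication by $k\ge1$ on $E$, again a space over $E$,

-- $\tilde Z$, the pull back of $Z$ by the universal cover $\C\to E$.

\noindent We regard $Z_0$ also as the fiber over $0$ in $Z(k)$ and in $\tilde Z$. We call $Z$ \emph{homologically fibered} if $Z_0\subset\tilde Z$ induces an isomorphism in integral homology.

\begin{theorem}[Non-invariance]\label{T1}
For every $n\ge9$ there are smooth complex projective varieties $X$ and $X'$ of dimension $n$, with fundamental group $\Z^2$, such that:
\begin{enumerate}
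\item The Albanese map of $X'$ is a smooth morphism onto $E$. Hence $X'$ satisfies {\rm (A)} and {\rm (A$^+$)}.
\item Every holomorphic one-form on $X$, or on a finite \'etale cover of $X$, has a zero. Hence $X$ satisfies neither {\rm (A)} nor {\rm (A$^+$)}.
\item There is an orientation preserving diffeomorphism $X\to X'$ which induces an isomorphism of Hodge structures on cohomology in all degrees.
\end{enumerate}
\end{theorem}

Item 3 is derived from the following purely topological statement.

\begin{theorem}[Rigidity in finite covers]\label{T2}
Let $X,X'$ be closed connected oriented smooth manifolds of dimension $4m+2\ge6$. Let $f:X\to E$ and $f':X'\to E$ be smooth maps which induce isomorphisms on $\pi_1$. Assume that $f'$ is a submersion, that $0$ is a regular value of $f$, and that $X_0$ and $X_0'$ are identified with the same simply connected manifold $Y$. Suppose that:
\begin{enumerate}
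\item[(a)] $X$ is homologically fibered;
\item[(b)] $H^*(X';\Q)\to H^*(Y;\Q)$ is surjective;
\item[(c)] there is a compact smooth cobordism $\mathcal W$ over $E$ from $X$ to $X'$, such that $X\subset \mathcal W$ and $X'\subset\mathcal W$ are rational homology equivalences and the two inclusions of $Y$ in $\mathcal W$ are homotopic.
\end{enumerate}
Then for some $k$ there is a diffeomorphism $w:X(k)\to X'(k)$ with
\begin{equation}\label{E1}
w^*\big(c|_{X'(k)}\big)=c|_{X(k)}\qquad\text{for all } c\in H^*(\mathcal W;\Q).
\end{equation}
\end{theorem}
Here $c|_{X(k)}$ is the pull back of $c$ by $X(k)\to X\subset\mathcal W$.

Theorem \ref{T1} also shows that the number of independent forms is not topological.

\begin{obs}\label{O1}
For every $r\ge1$ there are mutually diffeomorphic smooth projective varieties $M_0,\dots,M_r$ of dimension $9r$, with $b_1=2r$, such that the maximal number of everywhere linearly independent holomorphic one-forms on $M_s$ is $s$.
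\end{obs}

The dimensions $4\le n\le8$ are not covered by our construction. Our diffeomorphism does not preserve the first Chern class, and we make no claim about invariance under deformation.

Section \ref{S2} collects the topological tools and section \ref{S3} defines the varieties. The proofs occupy sections \ref{S4}, \ref{S5} and \ref{S6}.

\section{Preparatory material}\label{S2}

\noindent{\bf Finite covers}

The spaces $Z(k)$, with $k$ ordered by divisibility, form a tower of coverings. We say that a cohomology class of $(Z(k),Z_0)$ \emph{dies} if its pull back to some $(Z(kl),Z_0)$ is zero.

\begin{proposition}\label{P21}
Let $Z$ be homologically fibered, with $(Z,Z_0)$ a finite CW pair.
\begin{enumerate}
\item If the $\Z^2$-module $M$ is a union of finite submodules, then every class in $H^*(Z(k),Z_0;M)$ dies.
\item If $\mathsf h^*$ is a cohomology theory with finitely generated coefficient groups, then every torsion class in $\mathsf h^*(Z(k),Z_0)$ dies.
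\end{enumerate}
\end{proposition}

\begin{proof}
Item 1. The cohomology of a finite pair commutes with direct limits of coefficients, so we may assume that $M$ is finite. Then $H^*(\tilde Z;M)=H^*(Z_0;M)$ is finite. For $k$ sufficiently divisible $k\Z^2$ acts trivially on it, and the spectral sequence of the covering $\tilde Z\to Z(k)$ reads
$$E_2^{p,q}=\mathrm{Hom}\big(\Lambda^p(k\Z^2),H^q(\tilde Z;M)\big)\ \Longrightarrow\ H^{p+q}(Z(k);M).$$
If $lM=0$, the passage from $k$ to $kl$ is zero on the columns $p>0$. Hence restriction maps $\varinjlim_k H^*(Z(k);M)$ isomorphically onto $H^*(Z_0;M)$, and the limit of the relative groups is zero.

Item 2. By item 1 and the Bockstein sequences, $\varinjlim_k H^*(Z(k),Z_0;\Gamma)$ is a $\Q$-vector space for every finitely generated abelian group $\Gamma$. So the limit of the Atiyah--Hirzebruch spectral sequences consists of $\Q$-vector spaces, in finitely many columns. Therefore $\varinjlim_k\mathsf h^*(Z(k),Z_0)$ is torsion free.
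\end{proof}

\noindent{\bf Blow-ups}

Let $P$ be an oriented smooth manifold, possibly with boundary. Let $V\subset P$ be a properly embedded neat submanifold whose normal bundle $N$ is given a complex structure, of rank $d\ge2$. One obtains the smooth blow-up $\pi:\Bl_VP\to P$ by replacing a tubular neighborhood of $V$ with the tautological line bundle over $\PP(N)$. Denote by $\zeta$ the first Chern class of this line bundle, and by $q:\PP(N)\to V$ and $\iota:\PP(N)\to\Bl_VP$ the natural maps. We use the following standard facts, cf.\ \cite[\S2]{McD}.
\begin{enumerate}
\item[(B1)] The map $\pi$ induces an isomorphism on $\pi_1$. With coefficients in any field the map
$$H^*(P)\oplus\bigoplus_{r=0}^{d-2}H^{*-2r-2}(V)\to H^*(\Bl_VP),\qquad (x,(y_r))\mapsto\pi^*x+\sum_r\iota_!(\zeta^rq^*y_r),$$
is an isomorphism. It commutes with passing to covers and with restriction to submanifolds transverse to $V$, boundary components included.
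\item[(B2)] Up to diffeomorphism $\Bl_VP$ depends only on $V\subset P$ and on the homotopy class of the complex structure of $N$. For complex manifolds it is the holomorphic blow-up. These diffeomorphisms commute with $\pi$ up to homotopy and respect the isomorphism in (B1).
\end{enumerate}
Where $P$ and $V$ are submersive over $E$ we use fiber preserving tubular neighborhoods, so that the blow-up is performed fiber by fiber.

\medskip
\noindent{\bf Surgery}

We need three facts, for which we refer to \cite{W,MM}.
\begin{enumerate}
\item[(S1)] Let $W$ be a compact stably framed $7$-manifold and $g$ a map from $W$ to a finite connected complex. Any element of $\pi_{r+1}(g)$ with $r\le3$ can be killed by a framed surgery on an $r$-sphere in the interior of $W$, and finitely many such surgeries make $g$ $3$-connected \cite[Theorems 1.1, 1.2]{W}.
\item[(S2)] A homotopy equivalence $w:X\to X'$ of closed smooth manifolds has a normal invariant $\eta(w)\in[X',G/O]$, compatible with finite covers and with transverse restriction to submanifolds. The space $G/O$ is an infinite loop space with finitely generated homotopy groups. The Pontryagin character identifies $[-,G/O]\otimes\Q$ with $\bigoplus_{i>0}H^{4i}(-;\Q)$, and $\eta(w)$ is torsion if $w$ preserves the rational Pontryagin classes.
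\item[(S3)] Suppose that $X'$ is oriented, of dimension $4m+2\ge6$, with $\pi_1=\Z^2$. Recall that $\mathrm{Wh}(\Z^2)=0$. If $\eta(w)=0$, then the class of $w$ in the smooth structure set is obtained from the identity by the action of an element of $L_{4m+3}(\Z[\Z^2])$. This action is compatible with transfer to finite covers, and $w$ is homotopic to a diffeomorphism if the element is zero. By Shaneson's splitting theorem \cite{Sh} this group is $(\Z/2)^2$, generated by the products of the Kervaire surgery problem with the two coordinate circles of the torus.
\end{enumerate}

\section{The varieties $V$, $V'$, $X$ and $X'$}\label{S3}

\subsection{The centers}

Choose disjoint reduced divisors $D_2,D_3$ on $E$, of degrees $4$ and $3$. For $p=2,3$ choose a line bundle $\ell_p$ and a section $s_p$ of $\ell_p^{\otimes p}$ with divisor $D_p$. Thus $\deg\ell_2=2$ and $\deg\ell_3=1$. Let
$$\gamma_p:C_p=\{x_p^p=s_p\}\to E$$
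be the associated cyclic cover, with group $\mu_p$. Embed $\mu=\mu_2\times\mu_3$ in an elliptic curve $A$, on which it acts by translations. For $\epsilon=0,1$ define
$$T^\epsilon=\{(c_2,c_3,u,b)\in C_2\times C_3\times E\times E\mid \gamma_2(c_2)=u+\epsilon b,\ \gamma_3(c_3)=u-\epsilon b\},$$
$$V^\epsilon=(T^\epsilon\times A)/\mu,\qquad B=(A/\mu)\times E\times E.$$
Here $\mu$ acts diagonally, hence freely. All these are spaces over $E$ by the coordinate $b$. The coordinates $([a],u,b)$ define a finite morphism $h^\epsilon:V^\epsilon\to B$. Write
$$V=V^1,\quad h=h^1,\qquad V'=V^0,\quad h'=h^0.$$
The fibers $V_0$ and $V_0'$ are the same surface $S$, and $h=h'$ on $S$. Near its critical points $V\to E$ is an instance of the quotient construction of \cite{CK,CKSW1}. Item 2 below shows that $V$ is a rational cohomology torus in the sense of \cite{DJL}.

\begin{proposition}\label{P31}\
\begin{enumerate}
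\item $V$ and $V'$ are smooth connected projective threefolds, and $V'=S\times E$. The map $V\to E$ has critical points, and $0$ is a regular value.
\item The maps $h,h'$ are rational homology equivalences. This remains true for their pull backs to $B(k)$, and after restriction over any compact submanifold of $E$, with or without boundary.
\item $V$ is homologically fibered.
\end{enumerate}
\end{proposition}

\begin{proof}
Item 1. We have $T^0=(C_2\times_EC_3)\times E$, and the first factor is smooth since $D_2\cap D_3=\emptyset$. The map $T^1\to C_2\times C_3$ is a pull back of the isogeny $(u,b)\mapsto(u+b,u-b)$, hence \'etale. The curve $C_2\times_EC_3$ is connected because $2$ and $3$ are coprime. The surface $T^1$ is connected because the finite flat map $T^1\to E\times E$ has a fiber consisting of one point.

On $T^1$ we have $2\,db=d\gamma_2-d\gamma_3$. This form vanishes exactly where $u+b\in D_2$ and $u-b\in D_3$. Such points exist, and none has $b=0$.

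Item 2. The connected group $A$ acts on $V^\epsilon$, preserving the fibers over $E$. So its subgroup $\mu$ acts trivially on the homology of $V^\epsilon$ and of every pull back of $V^\epsilon$. The map $h^\epsilon$ is the quotient by $\mu$, and the claim follows by transfer.

Item 3. By the same argument, dividing by $\mu_2$ does not change the homology of $(\tilde V,S)$ with coefficients in $\Z[1/2]$. The coordinates $(c_3,b)$ identify $T^1/\mu_2$ with $C_3\times E$, so $V/\mu_2$ is a product over $E$. Hence $H_*(\tilde V,S;\Z[1/2])=0$. Likewise $T^1/\mu_3=C_2\times E$ gives $H_*(\tilde V,S;\Z[1/3])=0$. Together these imply $H_*(\tilde V,S;\Z)=0$.
\end{proof}

We also need the tangent bundles. Let $F_p$ be the flat line bundle of order $p$ on $A/\mu$ defined by the character $\mu\to\mu_p$. Consider on $B$ the line bundles
$$L_2=F_2\otimes(u+\epsilon b)^*\ell_2,\qquad L_3=F_3\otimes(u-\epsilon b)^*\ell_3.$$
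The threefold $V^\epsilon$ is cut out transversally in the total space of $L_2\oplus L_3$ by the equations $x_2^2=s_2$ and $x_3^3=s_3$. Splitting the tangent sequences gives a stable isomorphism of $C^\infty$ complex bundles
\begin{equation}\label{E2}
TV^\epsilon\cong (h^\epsilon)^*\tau^\epsilon,\qquad \tau^\epsilon:=\C^3+L_2+L_3-L_2^{\otimes2}-L_3^{\otimes3}.
\end{equation}
Along $S$ we have $TV^\epsilon=TS\oplus\C$, and $S$ is cut out transversally over $B_0$ by the same equations for both values of $\epsilon$. We choose the splittings first along $S$, so that the restriction of (\ref{E2}) to $S$ is independent of $\epsilon$.

For a homomorphism $\lambda:B\to E$ let $\theta(\lambda)\in H^2(B;\Z)$ be the pull back of the class of a point. Then $\theta(\lambda)^2=0$ and $\theta(u+b)+\theta(u-b)=2\theta(u)+2\theta(b)$. Since $c_1(L_2)=2\theta(u+\epsilon b)$ and $c_1(L_3)=\theta(u-\epsilon b)$, we obtain
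\begin{equation}\label{E3}
\ch(\tau^\epsilon)=3-2\theta(u+\epsilon b)-2\theta(u-\epsilon b)=3-4\theta(u)-4\epsilon\,\theta(b).
\end{equation}

\subsection{Definition and properties of $X$ and $X'$}

We embed the centers by generic projection, as in \cite{CKSW2}. Choose a very ample line bundle $\mathcal H$ on $B$ so positive that, for both values of $\epsilon$, its pull back to $V^\epsilon$ is very ample and all its sections over $S$ extend to $V^\epsilon$.

Embed $V^\epsilon$ by the complete linear system. The tangent lines, together with the secants through two points of the same fiber over $E$, sweep out a set of dimension at most $6$. A general center of projection of codimension $7$ misses this set. Hence a dense Zariski open set of $7$-tuples of sections defines closed embeddings $V^\epsilon\subset E\times\PP^6$ over $E$. The two open sets restrict onto dense open sets of $7$-tuples of sections over $S$, and these intersect. So we can fix embeddings
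$$V\subset E\times\PP^6,\qquad V'\subset E\times\PP^6$$
given by $7$-tuples which agree on $S$. Denote their normal bundles by $\nu$ and $\nu'$. Both restrict on $S$ to the normal bundle of $S$ in $\PP^6$.

Let $\mathcal E=\ell_3^{-1}\oplus\ell_3^{-1}$, a bundle of rank $2$ and degree $-2$ on $E$. With projective bundles parametrizing lines, put
$$P=\PP(\mathcal E\oplus\mathcal O)\times\PP^6,\qquad P'=\PP(\mathcal E^*\oplus\mathcal O)\times\PP^6 .$$
The zero sections of $\mathcal E$ and $\mathcal E^*$ embed $E\times\PP^6$ in $P$ and in $P'$. Define the smooth projective ninefolds
$$\boxed{X=\Bl_VP,\qquad X'=\Bl_{V'}P'}$$
and let $f,f'$ be their projections to $E$. The varieties of Theorem \ref{T1} will be finite covers of these.

\begin{proposition}\label{P32}
For every $k$ the variety $X'(k)$ satisfies item 1, and $X(k)$ satisfies item 2, of Theorem \ref{T1}. Their projections to $E$ induce isomorphisms on $\pi_1$.
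\end{proposition}

\begin{proof}
The last claim follows from (B1). It implies that every connected finite \'etale cover of $X$ or $X'$ has $b_1=2$, so its holomorphic one-forms are the multiples of the pull back of $df$ or $df'$. The map $f'$ is smooth since $P'$ and $V'$ are smooth over $E$. This gives item 1.

Let $v$ be a critical point of $V\to E$. The differential of $P\to E$ at $v$ descends to a linear form on the normal space of $V$. Choose a line in its kernel. At the corresponding point of the exceptional divisor, the image of $d\pi$ is spanned by $T_vV$ and this line. So $df$ vanishes there, which gives item 2.
\end{proof}

A Hermitian metric gives a conjugate linear isomorphism $\mathcal E^*\oplus\mathcal O\to\mathcal E\oplus\mathcal O$, hence a diffeomorphism $P'\to P$ over $E$ which is the identity on $E\times\PP^6$. It preserves orientation because complex conjugation on $\PP^2$ does. We use it to \emph{identify $P'$ with $P$}. Then we have two embeddings $i:V\to P$ and $i':V'\to P$, equal on $S$, with complex normal bundles $\nu\oplus\mathcal E$ and $\nu'\oplus\overline{\mathcal E}$.

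On $\mathcal E_0=\C^2$ the complex structures $J$ and $-J$ are joined by the path $\cos t\,J+\sin t\,K$, where $J,K$ are anticommuting quaternionic units. Therefore a homotopy supported near $0\in E$ changes the complex structure of $\overline{\mathcal E}$ to one which equals $J$ over $0$. Call the resulting complex bundle $\mathcal E'$. By (B2), $X$ and $X'$ are diffeomorphic to the smooth blow-ups of $P$ along $V$ and $V'$ with the normal bundles
$$N=\nu\oplus\mathcal E,\qquad N'=\nu'\oplus\mathcal E' .$$
These agree on $S$, complex structures included.

\begin{proposition}\label{P33}
There exist a map $j:B\to P$ over $E$ and a stable complex bundle $\xi$ on $B$, together with:
\begin{enumerate}
\item homotopies $i\simeq jh$ and $i'\simeq jh'$ over $E$, which agree on $S$;
\item stable complex isomorphisms $N\cong h^*\xi$ and $N'\cong h'^*\xi$, which agree on $S$;
\item a stable real isomorphism $j^*TP\cong\xi$.
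\end{enumerate}
\end{proposition}

\begin{proof}
Item 1. Seven sections of $\mathcal H$ without common zero define $e:B\to\PP^6$. Put $j=(b,e):B\to E\times\PP^6\subset P$. On the $6$-dimensional complex $V\cup_SV'$, both $i\cup i'$ and $j\circ(h\cup h')$ are given by nowhere vanishing sections of the pull back of $\mathcal H^{\oplus7}$. This bundle has real rank $14$, so the two sections are homotopic through nowhere vanishing ones.

Item 2. These homotopies and (\ref{E2}) give stable isomorphisms $N\cong h^*\xi$ and $N'\cong h'^*\xi'$, where
$$\xi=e^*T\PP^6+\C+\mathcal E-\tau^1,\qquad \xi'=e^*T\PP^6+\C+\mathcal E'-\tau^0.$$
Over $B_0$ the two expressions coincide term by term, and the two isomorphisms agree on $S$. We have $\ch(\mathcal E)=2-2\theta(b)$ and $\ch(\mathcal E')=2+2\theta(b)$. By (\ref{E3}),
$$\ch(\mathcal E-\tau^1)=-1+4\theta(u)+2\theta(b)=\ch(\mathcal E'-\tau^0).$$
The Chern character is injective on the $K$-theory of a torus, so $\xi=\xi'$ in $K(B)$. Since $B_0$ is a retract of $B$, the map $K(B,B_0)\to K(B)$ is injective. Hence the difference class of $\xi$ and $\xi'$ in $K(B,B_0)$ is zero. This means that their identification over $B_0$ extends to a stable isomorphism over $B$, and item 2 follows.

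Item 3. We have $j^*TP-\xi=\tau^1$. By (\ref{E3}), $\tau^1$ equals $\C+(u+b)^*\ell_2^{-1}+(u-b)^*\ell_2^{-1}$ in $K(B)$. A line bundle of even degree on $E$ has $w_2=0$, so it is stably trivial as a real bundle. Hence so is $\tau^1$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

In this section $X$ and $X'$ are any manifolds as in Theorem \ref{T2}. The bundle $X'$ is homologically fibered, so Proposition \ref{P21} applies to both.

\medskip
\noindent{\it Step 1. A map to the rationalization.}

Let $\ell:X'\to\hat X'$ be the fiberwise rationalization of $X'\to E$, cf.\ \cite{BK}. Thus $\hat X'\to E$ is a fibration with fiber $Y_\Q$, and $\ell$ induces isomorphisms on $\pi_1$ and on rational cohomology.

By (b), $\Z^2$ acts trivially on $H_*(Y;\Q)$. It therefore acts nilpotently on each $\pi_r(Y)\otimes\Q$, cf.\ \cite[Chapter II]{HMR}. In other words these modules are iterated extensions of the trivial module $\Q$. By (c) it follows that
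$$H^*(\mathcal W,X';\pi_r(Y)\otimes\Q)=0\quad\text{for all }r.$$
By obstruction theory $\ell$ extends to a map $\Phi:\mathcal W\to\hat X'$ over $E$, which is again a rational cohomology isomorphism. The two inclusions of $Y$ in $\mathcal W$ are homotopic. So $\Phi|_X$ is homotopic to a map $\varphi:X\to\hat X'$ with $\varphi|_Y=\ell|_Y$. The map $\varphi$ induces the identity of $\Z^2$ on $\pi_1$.

\medskip
\noindent{\it Step 2. A homotopy equivalence.}

The homotopy fiber $\mathcal F$ of $\ell$ is that of $Y\to Y_\Q$. It is connected, and it is a simple space because $Y$ is simply connected. The exact sequences
$$0\to\pi_{r+1}(Y)\otimes\Q/\Z\to\pi_r(\mathcal F)\to\mathrm{Torsion}(\pi_r(Y))\to0$$
show that $\pi_r(\mathcal F)$ is a torsion group in which only finitely many elements are killed by any given positive integer. As a module over $\pi_1(\hat X')=\Z^2$ it is therefore a union of finite submodules.

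We lift $\varphi$ through the Moore--Postnikov tower of $\ell$, relative to the given lift $Y\subset X'$. Suppose that a lift to some stage has been found on $X(k)$. The next obstruction lies in $H^{r+1}(X(k),Y;\pi_r(\mathcal F))$ and is natural under coverings. It dies by Proposition \ref{P21} item 1. Only $r<\dim X$ matters. After finitely many steps we obtain a map $X(k)\to X'$ which is the identity on $Y$ and which lifts, up to homotopy, the composition of $X(k)\to X$ with $\varphi$.

On $\pi_1$ this map is the inclusion $k\Z^2\subset\Z^2$. So it lifts to a map
$$w:X(k)\to X'(k),\qquad w|_Y=\mathrm{id},$$
which is an isomorphism on $\pi_1$. The inclusions $Y\subset\tilde X$ and $Y\subset\tilde X'$ are homology equivalences of simply connected spaces. By Whitehead's theorem $w$ is a homotopy equivalence.

Since $E$ is aspherical, $w$ commutes with the projections to $E$ up to homotopy relative to $Y$. Since $X'(k)\to E$ is a smooth bundle, we may deform $w$, relative to $Y$, to a smooth map over $E$.

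Every $c\in H^*(\mathcal W;\Q)$ is of the form $\Phi^*\hat c$, and then $c|_{X'}=\ell^*\hat c$ and $c|_X=\varphi^*\hat c$. Hence $w$ satisfies (\ref{E1}). All these properties of $w$ persist when $k$ is replaced by a multiple.

\medskip
\noindent{\it Step 3. The normal invariant.}

Apply (\ref{E1}) to the Pontryagin classes of $\mathcal W$. It shows that $w$ preserves the rational Pontryagin classes, so $\eta(w)$ is torsion by (S2).

As $w$ is a map over $E$ and $0$ is a regular value, $w$ is transverse to $Y$ and $w^{-1}(Y)=Y$. The restriction of $\eta(w)$ to $Y$ is thus the normal invariant of the identity, which is zero. Hence $\eta(w)$ comes from a class $\bar\eta\in[X'(k)/Y,G/O]$. By (b) the map
$$H^*(X'(k),Y;\Q)\to H^*(X'(k);\Q)$$
is injective, so $\bar\eta$ is torsion too. It dies by Proposition \ref{P21} item 2. After replacing $k$ by a multiple we have $\eta(w)=0$.

\medskip
\noindent{\it Step 4. The action of the Wall group.}

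We argue as in the classification of homotopy tori \cite[\S15A]{W}. By (S3), $w$ is obtained from the identity by the action of some $\alpha\in L_{4m+3}(\Z[\Z^2])=(\Z/2)^2$. Under multiplication by $2$ on $E$, the preimage of a coordinate circle consists of two parallel copies of it. So the transfer multiplies each generator by $2$, and the transfer of $\alpha$ is zero. Hence the lift $X(2k)\to X'(2k)$ of $w$ is homotopic to a diffeomorphism, which still satisfies (\ref{E1}).\qed

\section{Proof of Theorem \ref{T1}}\label{S5}

We return to the varieties of section \ref{S3}, and write $I=[0,1]$.

\medskip
\noindent{\it A rational cobordism between the centers}

\begin{proposition}\label{P51}
For some $k$ there is a compact neat submanifold $W\subset P(k)\times I$, with a complex structure on its normal bundle, such that:
\begin{enumerate}
\item $\partial W=V(k)\times0\ \cup\ V'(k)\times1$, and the complex structure restricts to those of $N$ and $N'$;
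\item over a disc $D\subset E$ around $0$, the pair $(P(k)\times I,W)$ with its normal complex structure is the product of $(P_0,S)$ with $D\times I$;
\item $h$ and $h'$ extend to a rational homology equivalence $g:W\to B(k)$.
\end{enumerate}
\end{proposition}

Item 2 is understood after the following adjustment. Take a disc of regular values of $V\to E$ around $0$. Let $\rho:E\to E$ be a smooth map which preserves this disc, is the identity outside a compact part of it, and collapses a neighborhood of a smaller closed disc $D$ to $0$. Pull back by $\rho$ the manifolds $P,V,V',B$ and all the data of Proposition \ref{P33}. By Ehresmann's theorem this does not change the pairs $(P,V)$ and $(P,V')$ up to diffeomorphism over $E$, and it changes the other data only by homotopies. Now all data are products over $D$, and the primed and unprimed ones coincide there. In a cover we replace $D$ by the component of its preimage containing $0$, and we shrink $D$ when needed.

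\begin{proof}
{\it Step 1. A framed cobordism.} Proposition \ref{P33} gives stable real isomorphisms
\begin{equation}\label{E4}
TV\oplus N\cong i^*TP\cong h^*j^*TP\cong h^*\xi\cong N,
\end{equation}
hence a stable framing of $V$. The same holds for $V'$, and the two framings agree over $D$.

Lift $h$ and $h'$ to embeddings in $B\times\mathbb R^R$, with $R$ large, which agree over $D$. Since $B$ is parallelizable, the Pontryagin--Thom construction gives two maps $B\to\Omega^RS^R$ which agree on $B_0\times D$. The successive obstructions to a homotopy between them, relative to $B_0\times D$, lie in the groups
$$H^r(B,B_0;\pi_{R+r}(S^R)),\qquad 1\le r\le6.$$
The coefficient groups are finite, so the obstructions die by Proposition \ref{P21}. We pass to a cover on which the homotopy exists and drop $k$ from the notation. Transversality gives a stably framed cobordism $W$ from $V$ to $V'$, of dimension $7$, with a map $g:W\to B$ extending $h$ and $h'$. Over $D$ it is the product $S\times D\times I$.

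{\it Step 2. Surgery.} A superscript $\circ$ denotes the part over $E\setminus\mathrm{int}\,D$, and homology has rational coefficients. By (S1) we may assume that $g:W^\circ\to B^\circ$ is $3$-connected. Put
$$K_r=\ker\big(H_r(W^\circ)\to H_r(B^\circ)\big).$$
By Proposition \ref{P31} item 2, $g_*$ is surjective and the natural maps give isomorphisms
$$H_{r+1}(B^\circ,W^\circ)\cong K_r,\qquad K_r\cong H_r(W^\circ,V^\circ),\qquad K_r\cong H_r(W^\circ,V'^\circ).$$
The boundary of $W^\circ$ consists of $V^\circ$, $V'^\circ$ and the collar $S\times\partial D\times I$. Poincar\'e--Lefschetz duality therefore shows that the intersection pairing $K_r\times K_{7-r}\to\Q$ is perfect. As $K_r=0$ for $r\le2$, it is enough to arrange $K_3=0$.

Suppose that $K_3\ne0$. We argue as in \cite[\S5]{KM}. By the relative Hurewicz theorem some element of $\pi_4(g)$ has a nonzero image $x\in K_3$. Perform surgery on it along an embedded $S^3\times D^4$, with closed complement $U\subset W^\circ$. The map $H_4(W^\circ)\to H_4(W^\circ,U)=\Q$ is the intersection with $x$, and it is surjective because the pairing is perfect. Hence $H_3(U)\cong H_3(W^\circ)$. The new manifold $U\cup(D^4\times S^3)$ then has third homology $H_3(W^\circ)/\Q x$, and its map to $B^\circ$ is still $3$-connected. Thus $\dim K_3$ drops by one.

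After finitely many surgeries all $K_r$ vanish. The part over $D$ is unchanged, so by the Mayer--Vietoris sequence $g:W\to B$ is a rational homology equivalence. This is item 3.

{\it Step 3. The embedding.} Put $\Sigma=V\cup V'\cup(S\times D\times I)\subset W$. By Proposition \ref{P33} item 1 and homotopy extension, $jg$ is homotopic over $E$ to a map given on $\Sigma$ by $i$ and $i'$. Combine it with a function $W\to I$ which extends the obvious one on $\Sigma$. Since $\dim(P\times I)=19>2\cdot7$, a small perturbation relative to $\Sigma$ turns this into a neat embedding $W\subset P\times I$. The image of $W^\circ$ stays away from the fibers over a smaller disc.

Let $N_W$ be the normal bundle. The framing of $W$ gives a stable real isomorphism
$$N_W\cong g^*j^*TP\cong g^*\xi .$$
The framing was defined by (\ref{E4}), simultaneously on $V$ and $V'$. So over $\Sigma$ this isomorphism is homotopic to the complex isomorphism of Proposition \ref{P33} item 2. Consequently the given complex structure on $N_W|_\Sigma$ extends stably over $W$. The bundle $N_W$ has real rank $12$, the map $O(12)/U(6)\to O/U$ is $11$-connected, and $\dim W=7$. Hence the complex structure extends to $N_W$ itself. This gives items 1 and 2.
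\end{proof}

\noindent{\it Completing the proof}

Replace $P,V,V',B,X,X'$ by their covers from Proposition \ref{P51}, and regard $X,X'$ as smooth blow-ups. They have real dimension $18=4\cdot4+2$. Their common fiber over the regular value $0$ is $Y=\Bl_S(\PP^2\times\PP^6)$, which is simply connected. The map $f'$ is a submersion, and $f,f'$ induce isomorphisms on $\pi_1$. We check the other hypotheses of Theorem \ref{T2} by means of (B1).
\begin{enumerate}
\item[(a)] Both $P$ and $V$ are homologically fibered, the second by Proposition \ref{P31} item 3. So $Y\subset\tilde X$ is a cohomology isomorphism over every field, hence an integral homology isomorphism.
\item[(b)] The rational cohomology of $P$ surjects onto that of $P_0$, and that of $V'=S\times E$ surjects onto that of $S$. So $H^*(X';\Q)\to H^*(Y;\Q)$ is surjective.
\item[(c)] Put $\mathcal W=\Bl_W(P\times I)$. It is a cobordism over $E$ from $X$ to $X'$ which contains $Y\times I$. Since $g,h,h'$ are rational homology equivalences, so are the inclusions of $V$ and $V'$ in $W$. Hence so are the inclusions of $X$ and $X'$ in $\mathcal W$.
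\end{enumerate}
Theorem \ref{T2} gives a diffeomorphism $w:X(k)\to X'(k)$ which satisfies (\ref{E1}). By (B2) we may regard it as a diffeomorphism of the projective varieties. Applying (\ref{E1}) to the pull back of the orientation class of $P$ shows that $w$ preserves orientation.

It remains to compare the Hodge structures. The ring $H^*(P;\C)$ is generated by $H^*(E;\C)$ and two tautological classes of type $(1,1)$. The identification of $P'$ with $P$ preserves these generators up to sign, so it preserves Hodge types. By (B1), $H^*(\mathcal W;\C)$ is spanned by the classes
$$\pi^*x\quad\text{and}\quad\iota_!(\zeta^rq^*g^*y),$$
with $x\in H^*(P;\C)$ and $y\in H^*(B;\C)$ of pure type. Since $h$ and $h'$ are holomorphic, each of them pulls back to classes of the same type on $X(k)$ and $X'(k)$. These pull backs span the cohomology, by (B1) and Proposition \ref{P31} item 2, because $P(k)\to P$ and $B(k)\to B$ are rational homology equivalences. By (\ref{E1}), $w^*$ preserves Hodge types.

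Together with Proposition \ref{P32} this proves Theorem \ref{T1} for $n=9$. For $n>9$ multiply both varieties by $\PP^{n-9}$.\qed

\section{Proof of Observation \ref{O1}}\label{S6}

Let $X,X'$ be as in Theorem \ref{T1} with $n=9$, and put $M_s=(X')^s\times X^{r-s}$. These varieties are mutually diffeomorphic and have $b_1=2r$. The space of holomorphic one-forms on $M_s$ has a basis with one form pulled back from each factor. The $s$ forms coming from $X'$ are everywhere linearly independent. The other $r-s$ forms have a common zero, at which the values of all holomorphic one-forms span a space of dimension $s$. So no $s+1$ forms are everywhere independent.\qed

\end{document}
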